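# Three-dimensional vortex sheets with free edges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study vortex sheets in a three-dimensional ideal fluid that are carried by a compact surface whose boundary lies free in the fluid. For sheets without an edge, local existence for analytic data has been known since 1981. We prove local existence and uniqueness for analytic surfaces with boundary, of arbitrary topology, when the jump of the velocity potential vanishes at the edge like $\mathrm{dist}^{3/2}$ times an analytic function. The resulting flows are weak solutions of the Euler equations and conserve energy. We also show that this edge behaviour is forced: for every finite-energy Euler flow carried by a surface that is smooth up to its edge, the jump equals $\mathrm{dist}^{3/2}$ times a smooth function. The admissible edge exponents are therefore exactly $3/2, 5/2, 7/2,\dots$ The existence proof writes the Birkhoff–Rott integral as an average over chords of a disc, which gives a supremum-norm estimate in the complex domain with no loss at the edge.

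## 1 Introduction

A vortex sheet is a surface across which the velocity of an ideal incompressible fluid jumps tangentially. Sheets are the basic inviscid model of wakes, mixing layers and starting vortices [24]. Parametrise the surface by $X(t,\cdot):M\to\mathbb R^3$ and record the velocity jump by a closed 1-form $\alpha$ on $M$. The motion is then governed by the Birkhoff–Rott equation

$$
\partial_tX(a)=\mathcal U[X](a):=\mathrm{p.v.}\!\int_M\omega(b)\times K\big(X(a)-X(b)\big),\qquad \omega=\alpha\wedge \mathrm dX,\qquad K(z)=\frac{z}{4\pi(z\cdot z)^{3/2}},\tag{1.1}
$$

in which $\alpha$ does not depend on time [12].

Many of the classical sheets end in the fluid. Examples are the wake of a wing, the sheet left by the coffee spoon in Klein's thought experiment [13], and the sheet left by a disc that is given an impulse and then dissolved [27]. For these $M$ has a boundary, and we call $X(\partial M)$ the *free edge*.

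The mathematical problem is to solve (1.1) so that the induced velocity is an Euler flow. Because of the Kelvin–Helmholtz instability, the natural class of data is real-analytic. In the plane this is made precise in [2, 14, 28]. Sulem, Sulem, Bardos and Frisch [26] proved local existence for analytic sheets without an edge in two and three dimensions. Surface tension allows Sobolev data [1], again without an edge, and the corners and cusps treated in [3] lie on interfaces that have no endpoints.

Much less is known when there is an edge. In the plane there are explicit steady sheets [23, 24], and Delort's theorem [6] gives weak solutions for vorticity of one sign, without showing that they remain sheets. Moreover, a solution of (1.1) with endpoints need not be an Euler flow [15, 16]. We know of no previous local existence theorem for a three-dimensional sheet with a free edge.

In this paper we prove such a theorem for every compact oriented analytic surface with boundary, and we determine which edge behaviour is compatible with a smooth evolution. Suppose that near the edge $\alpha=\mathrm d\mu$, where $\mu$ is $\mathrm{dist}^\beta$ times an analytic function that does not vanish identically on the edge. We show that a smooth Euler sheet with these data exists if and only if $\beta\in\{3/2,5/2,\dots\}$.

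Heuristically, truncating the integral in (1.1) at the edge produces a term $\mathrm{dist}^{\beta-1}$, or a logarithm, in the velocity of the sheet. This term disappears when $\beta$ is a half-integer. The cancellation is the transmission property of Hörmander and Grubb [8, 9], familiar from crack problems [4]. The exponent $1/2$ is then excluded by a force concentrated on the edge.

Smoothness of the velocity is not enough to solve (1.1), however. A Cauchy–Kovalevskaya argument needs $\mathcal U[X]$ to be as regular as $\mathrm dX$, with no loss at all, on complex neighbourhoods of $M$. These neighbourhoods contain the complexified edge, along which $\alpha$ branches. The estimate that deals with this is Proposition 3.3, the main step of the paper.

Section 2 states the results. Section 3 proves existence, and Section 4 proves the law of the edge.

## 2 Main results

### 2.1 Smooth sheets and the law of the edge

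Let $M$ be a compact oriented smooth surface with boundary, not necessarily connected. Let $d_M$ be a smooth function that is positive in the interior and vanishes simply on $\partial M$. We regard $M$ as a domain in a closed surface $\hat M$, and write $H^{1/2}_M$ for the elements of $H^{1/2}(\hat M)$ supported in $M$.

A *strength* is a 1-form $\alpha=\alpha^0+\mathrm d\mu$, where $\mu\in H^{1/2}_M$ and $\alpha^0$ is smooth, closed and supported in the interior of $M$. Given a smooth embedding $X:M\to\mathbb R^3$, put $\Sigma=X(M)$ and

$$
u(x)=\int_M\omega\times K(x-X),\qquad \omega=\alpha\wedge\mathrm dX. \tag{2.1}
$$

In oriented coordinates $\omega=(\alpha_1\partial_2X-\alpha_2\partial_1X)\,\mathrm da$. The field $u$ is divergence-free and square integrable, and it is irrotational off $\Sigma$. Near the edge, $\mu$ is the jump of its potential. The requirement $\mu\in H^{1/2}_M$ is the usual finite-energy condition for a screen [25]. The form $\alpha^0$ carries the circulations. We write $\nu$ for the unit normal of $\Sigma$.

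**Definition 2.1.** A *smooth vortex sheet* on a time interval $I$ consists of a map $X\in C^\infty(I\times M;\mathbb R^3)$, with each $X(t,\cdot)$ an embedding, and strengths $\alpha_t=\alpha^0+\mathrm d\mu_t$, with $t\mapsto\mu_t$ weakly continuous in $H^{1/2}_M$, such that:

(i) $u\cdot\nu=\partial_tX\cdot\nu$ on the interior of the sheet, for every $t\in I$;

(ii) $u$ is a weak solution of the Euler equations, that is,
$$\iint \big(u\cdot\partial_t\psi+u\otimes u:\nabla\psi\big)\,\mathrm dx\,\mathrm dt=0$$
for all divergence-free $\psi\in C_c^\infty(I^\circ\times\mathbb R^3;\mathbb R^3)$.

The definition assumes nothing about $\mu_t$ at the edge beyond finite energy.

**Theorem 2.2.** *For every smooth vortex sheet and every $t\in I$ we have $\mu_t\in d_M^{3/2}C^\infty(M)$.*

### 2.2 The initial value problem

Real-analytic always means real-analytic up to the boundary, unless the interior is specified.

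**Condition 2.3.** The surface $M$ and its boundary are real-analytic, and so is $d_M$ near $\partial M$. The map $X_0:M\to\mathbb R^3$ is a real-analytic embedding. The 1-form $\alpha$ is closed and real-analytic in the interior of $M$. Near $\partial M$ it equals $\mathrm d(d_M^{3/2}m)$ with $m$ real-analytic.

Such an $\alpha$ is a strength, as one sees by cutting off $d_M^{3/2}m$.

**Theorem 2.4.** *Assume Condition 2.3.*

*a) There are $T>0$ and a real-analytic map $X:(-T,T)\times M\to\mathbb R^3$ with $X(0,\cdot)=X_0$ such that every $X(t,\cdot)$ is an embedding and (1.1) holds in the interior of $M$. This is the only real-analytic solution with these data.*

*b) The pair $(X,\alpha)$ is a smooth vortex sheet. The velocity $u$ and a pressure $P$ belong to $L^q_{\rm loc}$ for all $q<\infty$, and satisfy*
$$
\partial_tu+\operatorname{div}(u\otimes u)+\nabla P=0,\qquad \partial_t\tfrac12|u|^2+\operatorname{div}\big((\tfrac12|u|^2+P)u\big)=0 \tag{2.2}
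$$
*as distributions on $(-T,T)\times\mathbb R^3$. The energy $\frac12\int|u|^2\,\mathrm dx$ is constant.*

Together the two theorems classify the edge exponents.

**Corollary 2.5.** *Let the data be as in Condition 2.3, except that $\alpha=\mathrm d(d_M^\beta m)$ near $\partial M$, where $\beta>0$ and $m$ is real-analytic and not identically zero on $\partial M$. A smooth vortex sheet with initial data $(X_0,\alpha)$ exists on some interval $[0,T)$ if and only if $\beta\in\{3/2,5/2,7/2,\dots\}$.*

**Remark 2.6** (The flat disc). Let $X_0(a)=(a,0)$ on the unit disc. For Taylor's data $\mu=(1-|a|^2)^{1/2}$, the velocity $\mathcal U[X_0]$ is the constant $-\frac\pi4e_3$, so a rigid translation solves (1.1). By Theorem 2.2 this is not an Euler flow, and no smooth vortex sheet has these data. For $\mu=(1-|a|^2)^{3/2}$, Theorem 2.4 gives an Euler flow in which the disc starts to bend with velocity $-\frac{3\pi}{16}(2-3|a|^2)e_3$.

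**Remark 2.7** (Scope). The results are local in time and concern surfaces that are smooth up to the edge. We do not construct the spiral roll-up expected for $\beta=1/2$ [11], and we do not treat sheets attached to solid bodies.

## 3 Proofs for Section 2.2

### 3.1 Chords of the disc in the complex domain

Let $D\subset\mathbb R^2$ be the open unit disc. On $\mathbb C^2$ the dot product is bilinear and $|\cdot|$ is the Hermitian norm. For $0<\rho\le1$ put
$$
w(a)=1-a\cdot a,\qquad L(a)=|a|^2+|w(a)|,\qquad D_\rho=\{a\in\mathbb C^2:L(a)<1+\rho\}.
$$
The $D_\rho$ are the sublevel sets of Lundin's extremal function of the disc [17].

For $\theta\in S^1$ and $c\in[-1,1]$ define
$$
p=a\cdot\theta^\perp,\qquad s=a\cdot\theta,\qquad \ell^2=1-p^2,\qquad b(a,\theta,c)=p\,\theta^\perp+c\,\ell\,\theta .
$$
For real $a\in D$ and $\ell>0$, the point $b$ runs through the chord through $a$ in the direction $\theta$. In general,
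$$
b-a=(c\ell-s)\theta,\qquad w(a)=\ell^2-s^2,\qquad w(b)=\ell^2(1-c^2).
$$
Integration along such chords is classical in contact mechanics [10]. We shall use it for complex $a$.

**Lemma 3.1.**

*(i) $L$ is convex and invariant under conjugation, and $L=1$ exactly on $\bar D$. For $a=x+iy$ we have $L(a)-1\ge2|y|^2$. If $|x|<1$, then also $L(a)-1\le2|y|^2/(1-|x|^2)$.*

*(ii) $L(b(a,\theta,c))\le L(a)$ for either choice of the root $\ell$.*

*(iii) For every $\tau>0$ there is $C$ such that, whenever $1+\tau\le L(a)\le2$,*
$$
\int_{S^1}\int_{-1}^1\frac{|\ell|^2\sqrt{1-c^2}}{|c\ell-s|}\,\mathrm dc\,\mathrm d\theta\le C .
$$
*The integrand is taken to be zero when $\ell=0$.*

*Proof.* (i) The function $L$ is the maximum over $\gamma\in\mathbb R$ of $\cos\gamma+|a|^2-\operatorname{Re}(e^{i\gamma}a\cdot a)$. Each of these is a constant plus a non-negative real quadratic form, so $L$ is convex. We have $\operatorname{Re}w=1-|x|^2+|y|^2$ and $\operatorname{Im}w=-2x\cdot y$. The lower bound follows from $|w|\ge\operatorname{Re}w$. The upper bound follows from $|w|\le\operatorname{Re}w+(\operatorname{Im}w)^2/(2\operatorname{Re}w)$. The remaining claims are immediate.

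(ii) We have $L(b)=|p|^2+|\ell|^2\le|p|^2+|s|^2+|\ell^2-s^2|=L(a)$.

(iii) Note that $|\ell|^2\le2$. If $w(a)=0$, then $s=\pm\ell$ and the inner integral equals $\pi|\ell|$. Otherwise choose a square root $z=|z|e^{i\gamma}$ of $w(a)$ and put $v=\operatorname{Im}(e^{-i\gamma}a)\in\mathbb R^2$.

We first bound $v$ from below. The vector $A=e^{-i\gamma}(a,z)\in\mathbb C^3$ satisfies $|A|^2=L(a)$, $|A\cdot A|=1$ and $\operatorname{Im}A=(v,0)$. Hence
$$
L(a)^2-1=4|\operatorname{Re}A\times\operatorname{Im}A|^2\le4L(a)|v|^2,
$$
and so $|v|^2\ge\tau/4$.

Fix $\theta$ with $\ell\ne0$ and $\theta\cdot v\neq0$. Since $s^2+z^2=\ell^2$, we can write $s=\ell\cos\zeta$ and $z=\pm\ell\sin\zeta$, where $\zeta=\xi+i\eta$ and $0\le\xi\le\pi$. Computing $|\operatorname{Im}(s\bar z)|$ in two ways gives
$$|z||\theta\cdot v|=|\ell|^2|\sinh\eta|\cosh\eta.$$
In particular $\eta\ne0$. Since $|z|\ge|\ell|\sin\xi$, we obtain
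$$
|\theta\cdot v|\sin\xi\le 3|\eta|\qquad\text{if }|\eta|\le1. \tag{3.1}
$$

Now put $c=\cos\varphi$. For $0\le\varphi\le\pi$,
$$
|\cos\varphi-\cos\zeta|=2\Big|\sin\frac{\varphi+\zeta}2\Big|\Big|\sin\frac{\varphi-\zeta}2\Big|\ge\frac1\pi\,|\varphi-\zeta|\sin\varphi .
$$
Here we used $\sin\frac{\varphi+\xi}2\ge\frac12\sin\varphi$. As $\sin\varphi\le\sin\xi+|\varphi-\xi|$, the inner integral is at most
$$
\pi|\ell|\int_0^\pi\frac{\sin\varphi}{|\varphi-\zeta|}\,\mathrm d\varphi\le\pi|\ell|\Big(\pi+2\sin\xi\;\operatorname{arsinh}\frac{\pi}{|\eta|}\Big).
$$
This is bounded when $|\eta|\ge1$. When $|\eta|\le1$, (3.1) and the concavity of $\operatorname{arsinh}$ bound it by
$$C\big(1+\operatorname{arsinh}(3\pi/|\theta\cdot v|)\big).$$
This function of $\theta$ is integrable, uniformly for $|v|^2\ge\tau/4$. ∎

### 3.2 An atlas and a scale of Banach spaces

For an open set $O\subset\mathbb R^2$ write $O(\rho)=\{a\in D_\rho:\operatorname{Re}a\in O\}$. By Lemma 3.1(i), this set contains the segment from each of its points $a$ to $\operatorname{Re}a$. We use two kinds of oriented analytic charts $\iota_j$. Each comes with sets $O_j^1\subset O_j^2\subset O_j^3$.

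*Collar charts.* For each component of $\partial M$ choose an analytic collar $\iota_j:\{1-5\delta\le|x|\le1\}\to M$ that maps $\partial D$ onto that component. Put $O_j^k=\{|x|>1-(k+1)\delta\}$. For $0<\delta'\le\delta$, let $M_{\delta'}$ be the compact set obtained by removing from $M$ the images of $\{|x|>1-\delta'\}$.

*Interior charts.* For $z\in M_\delta$, let $\kappa_z$ be a coordinate map centred at $z$, obtained by translation from a fixed finite analytic atlas. For small $\lambda>0$ set
$$
\iota(x)=\kappa_z\Big(\frac{\lambda x}{\sqrt{\lambda^4+|x|^2}}\Big),\qquad O^k=\{|x|<(k+1)/8\}.
$$
With constants independent of $\lambda$ and $z$, we have
$$
\|(\mathrm d\iota)^{-1}\|\le C\lambda\ \text{ on the core }\{|x|<\lambda^2\},\qquad \|\mathrm d\iota\|\le C\lambda\ \text{ on }\{|x|\ge1/4\}. \tag{3.2}
$$
Choose finitely many interior charts whose cores cover $M_\delta$. For small $\lambda$ their images lie in $M_{\delta/2}$.

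The next lemma says that the outer part of each complexified chart lies in the inner part of another.

**Lemma 3.2.** *Let $\lambda$ be small enough. Every $x_0\in\overline{O_j^3}\setminus O_j^1$ has a neighbourhood $V\subset D$ and an index $k$ with the following property. For all small $\rho$, the map $\iota_k^{-1}\iota_j$ is holomorphic on $V(\rho)$ and sends it into $O_k^1(\rho)$.*

*Proof.* If $\iota_j(x_0)\in M_\delta$, let $\iota_k$ be an interior chart whose core contains this point. Otherwise $\iota_j$ is an interior chart, and the point lies in a collar $\iota_k$ at a position $x'$ with $1-\delta<|x'|\le1-\delta/2$.

In both cases (3.2) shows that the differential of $\iota_k^{-1}\iota_j$ at $x_0$ has norm at most $C\lambda$. So for small $V$ and $\rho$, the image $a'=x'+iy'$ of $a=x+iy\in V(\rho)$ satisfies
$$x'\in O_k^1,\qquad 1-|x'|^2\ge\delta/4,\qquad |y'|\le2C\lambda|y|.$$
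By Lemma 3.1(i), $L(a')-1\le16C^2\lambda^2\delta^{-1}(L(a)-1)$. The factor is less than $1$ for small $\lambda$. ∎

We now fix such a $\lambda$. Let $B_\rho$ be the space of maps $X:M\to\mathbb C^3$ such that each $X\circ\iota_j$ extends holomorphically to $O_j^2(\rho)$ and
$$
\|X\|_\rho=\max_j\sup_{O_j^2(\rho)}\big(|X\circ\iota_j|+|\mathrm d(X\circ\iota_j)|\big)<\infty .
$$
This is a Banach space whose norm dominates that of $C^1(M)$, and $X_0\in B_\rho$ for small $\rho$.

If $X$ is complex-valued and $C^1$-close to $X_0$, then $z=X(a)-X(b)$ satisfies $\operatorname{Re}(z\cdot z)\ge c\operatorname{dist}(a,b)^2$. Thus (1.1) defines $\mathcal U[X]$ in the interior of $M$, using the principal branch of the power. The principal value may be taken over coordinate discs in any chart, because the leading singularity of the kernel is odd.

By Condition 2.3, in every chart
$$
\omega=\sqrt w\;\Gamma\,\mathrm db,\qquad\Gamma=m_1\partial_2X-m_2\partial_1X, \tag{3.3}
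$$
where $m_1,m_2$ are real-analytic on $\overline{O_j^3}\cap\bar D$. In a collar chart this holds because $d_M/w$ is positive and analytic near $\partial D$. In an interior chart it holds because $\sqrt w$ is positive and analytic.

### 3.3 The Birkhoff–Rott integral loses no regularity

**Proposition 3.3.** *For every sufficiently small $\rho_0$ there are $r_0,C>0$ with the following property. If $\rho_0/2\le\rho\le\rho_0$ and $\|X-X_0\|_\rho<r_0$, then each $\mathcal U[X]\circ\iota_j$ extends holomorphically to $O_j^3(\rho)$ and is bounded there by $C$. The extension depends holomorphically on $X\in B_\rho$.*

*Proof.* We work in one chart and omit $\iota_j$ from the notation. Fix $a_0\in\overline{O^1_j}\cap\bar D$. Steps 1 to 4 construct and bound the extension on $B(a_0,\varepsilon')\cap D_\rho$, where $B(\cdot,\cdot)$ denotes a ball in $\mathbb C^2$. The radius $\varepsilon'$ does not depend on $\rho$.

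*Step 1: the amplitude.* Choose $\varepsilon>0$ so small that the following hold on the closure of $B(a_0,4\varepsilon)$:

- real parts lie in $O_j^2$;
- $X_0$, $m_1$ and $m_2$ are holomorphic;
- $\mathrm dX_0$ is close to the real injective matrix $\mathrm dX_0(a_0)$.

If $a_0\in D$, also take $\varepsilon<1-|a_0|$. The set $\mathcal B=B(a_0,4\varepsilon)\cap D_\rho$ is convex. For $a,b\in\mathcal B$ and $\theta\in S^1$ put
$$
q=\int_0^1\mathrm dX\big(a+\tau(b-a)\big)\theta\,\mathrm d\tau,\qquad g_\theta(a,b)=\frac{q\times\Gamma(b)}{8\pi(q\cdot q)^{3/2}} .
$$
For small $r_0$, $\operatorname{Re}(q\cdot q)$ is bounded below by a positive constant. Hence $g_\theta$ is holomorphic in $(a,b,X)$ and uniformly bounded.

*Step 2: the near region.* Let $s_0$ and $\ell_0\ge0$ be the values of $s$ and $\ell$ at $a_0$, so that $|s_0|\le\ell_0$. Define
$$
[c_-(\theta),c_+(\theta)]=\{c\in[-1,1]:|c\ell_0-s_0|\le\varepsilon\}.
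$$
If $\ell_0\le\varepsilon/2$, this is all of $[-1,1]$. If $\ell_0>\varepsilon/2$, we let $\ell$ be the root of $1-p^2$ close to $\ell_0$. It is holomorphic on $B(a_0,\varepsilon')$ once $\varepsilon'$ is small compared with $\varepsilon^2$.

After decreasing $\varepsilon'$, two facts hold for $a\in B(a_0,\varepsilon')\cap D_\rho$:

- If $c\in[c_-,c_+]$, then $b(a,\theta,c)\in B(a_0,2\varepsilon)\cap D_\rho$, by Lemma 3.1(ii).
- If $c\in[-1,1]\setminus[c_-,c_+]$, then $|c\ell-s|\ge\varepsilon/2$.

For real $a$, let $S(a)$ be the set of points $b(a,\theta,c)$ with $c\in[c_-,c_+]$. It is star-shaped about $a$, and $S(a_0)=\{b\in\bar D:|b-a_0|\le\varepsilon\}$. For real $a\in D\cap B(a_0,\varepsilon')$ we split
$$\mathcal U[X](a)=I_{\rm near}(a)+I_{\rm far}(a),$$
where $I_{\rm near}$ is the integral over $S(a)$.

*Step 3: the near integral.* Write $b=a+r\theta$ with $r\in\mathbb R$ and $\theta\in S^1$. These coordinates cover the plane twice, so $\mathrm db$ is replaced by $\frac12|r|\,\mathrm dr\,\mathrm d\theta$. Since $X(a)-X(b)=-rq$, formula (3.3) gives
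$$
I_{\rm near}(a)=\int_{S^1}\mathrm{p.v.}\!\int_{c_-}^{c_+}\frac{g_\theta(a,b)}{c\ell-s}\,\ell^2\sqrt{1-c^2}\,\mathrm dc\,\mathrm d\theta,\qquad b=b(a,\theta,c).
$$
For $|s|<\ell$ we have the elementary identity
$$\mathrm{p.v.}\!\int_{-1}^1\frac{\ell^2\sqrt{1-c^2}}{c\ell-s}\,\mathrm dc=-\pi s.$$
Therefore
$$
I_{\rm near}(a)=\int_{S^1}\Big[\int_{c_-}^{c_+}\frac{g_\theta(a,b)-g_\theta(a,a)}{c\ell-s}\,\ell^2\sqrt{1-c^2}\,\mathrm dc+g_\theta(a,a)\Lambda_\theta(a)\Big]\mathrm d\theta, \tag{3.4}
$$
where
$$
\Lambda_\theta(a)=-\pi s-\int_{[-1,1]\setminus[c_-,c_+]}\frac{\ell^2\sqrt{1-c^2}}{c\ell-s}\,\mathrm dc .
$$

The right side of (3.4) is holomorphic on $B(a_0,\varepsilon')\cap D_\rho$. Indeed, the difference quotient has a removable singularity. If $\ell_0>\varepsilon/2$, then $\ell$ is holomorphic. If $\ell_0\le\varepsilon/2$, the inner integral runs over $[-1,1]$ and is an even function of $\ell$. It is therefore holomorphic in $(a,\ell^2)$, and $\ell^2=1-p^2$ is a polynomial in $a$. Cauchy's inequality gives local bounds uniform in $\theta$, so integration in $\theta$ preserves holomorphy.

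Next we bound (3.4). By Step 2, $\Lambda_\theta$ is bounded. For the first term there are two cases.

- If $L(a)\ge1+\rho_0/4$, we bound the numerator by $2\sup|g_\theta|$ and apply Lemma 3.1(iii).
- If $L(a)\le1+\rho_0/4$, the segment from $a$ to $b$ lies in $B(a_0,2\varepsilon)\cap\{L\le1+\rho_0/4\}$. This set has positive distance from $\partial\mathcal B$, uniformly for $\rho\ge\rho_0/2$. Cauchy's inequality then bounds the difference quotient by $C\sup|g_\theta|$.

In both cases $|I_{\rm near}(a)|\le C$.

*Step 4: the far integral.* Let $\Theta=\{\theta:c_+(\theta)<1\}$. On this set $\ell_0>\varepsilon/2$, and $c_+=(s_0+\varepsilon)/\ell_0$ is smooth. Put
$$a_\tau=a_0+\tau(a-a_0),\qquad b_+(\tau,\theta)=b(a_\tau,\theta,c_+(\theta)).$$
For real $a$, the boundary of $S(a_\tau)$ consists of the curve $b_+(\tau,\cdot)|_\Theta$ and possibly an arc of $\partial D$. The arc slides along $\partial D$ and sweeps out no area. Stokes' formula therefore gives
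$$
\begin{aligned}
I_{\rm far}(a)={}&\int_{M\setminus S(a_0)}\omega(b)\times K\big(X(a)-X(b)\big)\\
&-\int_0^1\!\!\int_\Theta\ell\sqrt{1-c_+^2}\;\Gamma(b_+)\times K\big(X(a)-X(b_+)\big)\det(\partial_\tau b_+,\partial_\theta b_+)\,\mathrm d\theta\,\mathrm d\tau,
\end{aligned}
$$
where $\ell$ is evaluated at $a_\tau$.

Now let $a$ be complex. Convexity gives $a_\tau\in D_\rho$, so $b_+\in\mathcal B$ by Step 2. In both integrals the source point is equal or close to a real point of $M$ outside $\{|b-a_0|<\varepsilon\}$. Since $X_0$ is an embedding, the argument $z$ of $K$ satisfies $\operatorname{Re}(z\cdot z)\ge c>0$ when $\varepsilon'$ and $r_0$ are small. Hence $I_{\rm far}$ is holomorphic and bounded on $B(a_0,\varepsilon')\cap D_\rho$.

*Step 5: patching.* Finitely many of the balls $B(a_0,\varepsilon')$ cover $\overline{O_j^1}\cap\bar D$. For small $\rho_0$ they also cover $O_j^1(\rho_0)$. If two of them meet, their intersection with $D_\rho$ is convex and contains an open subset of $D$. So the local extensions agree. This proves the claim on $O^1_j(\rho)$ for every $j$.

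By Lemma 3.2 and compactness, finitely many sets $V(\rho)$ cover the rest of $O_j^3(\rho)$. On each of them we pull back the extension already obtained on $O_k^1(\rho)$. These extensions agree on overlaps, because they agree on $D$ and every point of an overlap is joined within it to its real part.

Finally, all the formulas above are holomorphic in $X$ for fixed $a$. Together with the uniform bound, this gives holomorphy in the supremum norm. ∎

### 3.4 Proof of Theorem 2.4

*Part a).* Let $\rho_0/2\le\rho'<\rho\le\rho_0$. Since $L$ is Lipschitz on bounded sets, each point of $O_j^2(\rho')$ is the centre of a ball of radius $c(\rho-\rho')$ contained in $O_j^3(\rho)$. We combine Proposition 3.3 with Cauchy's inequality, in $a$ and in $X$. For $X,X'$ in the ball of radius $r_0/2$ about $X_0$ in $B_\rho$, this gives
$$
\|\mathcal U[X]\|_{\rho'}\le\frac C{\rho-\rho'},\qquad\|\mathcal U[X]-\mathcal U[X']\|_{\rho'}\le\frac{C\,\|X-X'\|_\rho}{\rho-\rho'} .
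$$
Moreover $\mathcal U$ is holomorphic from that ball into $B_{\rho'}$.

These are the hypotheses of the abstract Cauchy–Kovalevskaya theorem of Nirenberg and Nishida [21, 22]. It provides $c_1>0$ and a solution of $\partial_tX=\mathcal U[X]$, $X(0)=X_0$. For each $\rho\in(\rho_0/2,\rho_0)$, the solution is holomorphic in $|t|<c_1(\rho_0-\rho)$ with values in the above ball of $B_\rho$.

The equation determines the Taylor coefficients of $X$ at $t=0$ recursively. They are real on $M$, because $\mathcal U$ commutes with complex conjugation. Any other real-analytic solution is holomorphic near $t=0$ with values in some $B_\rho$. Since $\rho_0$ can be taken arbitrarily small, it has the same Taylor coefficients, which proves uniqueness. For small real $t$, the map $X(t,\cdot)$ is $C^1$-close to $X_0$, and so it is an embedding.

*Part b).* Write $\dot X=\partial_tX$. The vorticity $\Omega=X_*\omega$ is the vector measure given by
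$$\langle\Omega,\psi\rangle=\int_M\alpha\wedge\big(\psi(X)\cdot\mathrm dX\big).$$
We have $\int_M\alpha\wedge\mathrm df=0$ for every smooth $f$, because $\alpha$ is closed and its local primitive vanishes on $\partial M$. Hence $\operatorname{div}\Omega=0$, and Cartan's formula gives
$$\partial_t\Omega=\operatorname{curl}F,\qquad F=X_*(\dot X\times\omega).$$
It follows that
$$
\partial_tu=F+\nabla\Pi,\qquad\Pi(x)=-\int_MK(x-X)\cdot(\dot X\times\omega).
$$
Off the sheet, $\partial_tu=\nabla\Pi$ and $\operatorname{curl}u=0$. So (2.2) holds there with $P=-\Pi-\frac12|u|^2$.

Next consider the sheet away from its edge. For a smooth density $f$, the integral $\int_\Sigma K(x-y)f(y)\,\mathrm dS$ is smooth up to each side, with limits $\mathrm{p.v.}\pm\frac12f\nu$. Write $\omega=\gamma\,\mathrm dS$, and let brackets denote jumps. Then
$$
\tfrac12(u_++u_-)=\mathcal U[X]=\dot X,\qquad[u]=\gamma\times\nu,\qquad[\Pi]=-\dot X\cdot[u]=-\big[\tfrac12|u|^2\big].
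$$
Thus $u_\pm\cdot\nu=\dot X\cdot\nu$ and $[P]=0$. These are the jump conditions for both equations in (2.2). Therefore (2.2) holds off the space-time edge $\mathcal E=\{(t,X(t,a)):a\in\partial M\}$.

It remains to remove $\mathcal E$. Since $\omega$ is bounded,
$$|u|+|\Pi|\le C\int_M|x-X|^{-2}$$
locally uniformly in $t$. The right side is $O(|\log\operatorname{dist}(x,\Sigma)|)$ near $\Sigma$ and $O(|x|^{-2})$ at infinity. Hence $u,P\in L^q_{\rm loc}$ for all $q<\infty$.

The set $\mathcal E$ has codimension two. So there are cut-offs $\chi_\varepsilon$, equal to $1$ near $\mathcal E$ and supported within distance $\varepsilon$ of it, whose $W^{1,3/2}_{\rm loc}$ norms are $O(\varepsilon^{1/3})$. Multiplying test functions by $1-\chi_\varepsilon$ and letting $\varepsilon\to0$ extends (2.2) across $\mathcal E$.

The energy flux is $O(|x|^{-4})$ at infinity, and the bound above makes the energy continuous in $t$. Hence the energy is constant. ∎

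## 4 Proofs for Section 2.1

### 4.1 The normal velocity and the transmission condition

Call a classical pseudo-differential operator *even* if the homogeneous terms of its symbol satisfy $p_k(a,-\xi)=(-1)^kp_k(a,\xi)$ for $k\ge0$. An even operator of order $1$ satisfies the transmission condition of type $1/2$. If its principal symbol is positive, its factorisation index is $1/2$.

We use the following results of Grubb [8, Proposition 4.1 and Theorems 4.2, 4.4]. Here $r_M$ denotes restriction to the interior of $M$.

**Theorem 4.1.** *There is a decreasing family of Banach spaces $H^{1/2(s)}\subset L^2(M)$, $s\ge1$, whose intersection is $d_M^{1/2}C^\infty(M)$, with the following properties.*

*(i) If $\mathsf A$ is an even operator of order $1$ on $\hat M$, then $r_M\mathsf A:H^{1/2(s)}\to H^{s-1}(M)$ is bounded.*

*(ii) If $\mathsf A$ also has positive principal symbol, this map is Fredholm. Moreover, $\mu\in H^{1/2}_M$ and $r_M\mathsf A\mu\in H^{s-1}(M)$ imply $\mu\in H^{1/2(s)}$.*

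**Lemma 4.2.** *For a smooth vortex sheet, $\mu_t=d_M^{1/2}m_t$ with $m_t\in C^\infty(M)$. The map $t\mapsto m_t$ is continuous into $C^1(M)$.*

*Proof.* Locally in $t$, extend $X$ to a smooth family of embeddings of a neighbourhood of $M$ in $\hat M$. Let
$$\mathsf Vf(a)=\frac1{4\pi}\int\frac{f(b)}{|X(a)-X(b)|}$$
be the single layer operator, acting on 2-forms $f$. In coordinates, with $q$ as in Section 3.3,
$$
\mathsf Vf(a)=\int_{S^1}\int_{\mathbb R}A(a,r,\theta)f(a+r\theta)\,\mathrm dr\,\mathrm d\theta,\qquad A=\frac1{8\pi|q|}.
$$
The amplitude $A$ is smooth and positive. By [5, Lemma B.1], such an operator is classical of order $-1$, with symbol terms
$$
2\pi\frac{i^k}{k!}\int_{S^1}\partial_r^kA(a,0,\theta)\,\delta^{(k)}(\theta\cdot\xi)\,\mathrm d\theta .
$$
It is therefore even, with positive principal symbol. This route to the transmission condition is the one used by Monard, Nickl and Paternain [18, Section 4.3] for normal operators of X-ray transforms.

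The field (2.1) is the curl of the Newtonian potential of $\omega$. Hence, as 2-forms,
$$u\cdot\nu\,\mathrm dS=\mathrm d\big((\mathsf V\omega)\cdot\mathrm dX\big).$$
Define
$$\mathsf W\mu=-\mathrm d\big(\mathsf V(\mathrm d\mu\wedge\mathrm dX)\cdot\mathrm dX\big),$$
divided by a fixed area form. This operator is $\mathsf V$ composed with two first-order differential operators, so it is even of order $1$. Its principal symbol is a positive multiple of $|\xi_1\partial_2X-\xi_2\partial_1X|^2$ times that of $\mathsf V$.

Choose smooth cut-offs with $\chi^2+\chi'^2=1$, where $\chi=1$ near $M$ and $\chi$ is supported in the neighbourhood above. For a fixed metric on $\hat M$, put
$$\mathsf A_t=\chi\mathsf W\chi+\chi'(1-\Delta)^{1/2}\chi'.$$
This operator satisfies the hypotheses of Theorem 4.1(ii). Condition (i) of Definition 2.1 says that $r_M\mathsf A_t\mu_t=f_t$, where $f_t$ is made up of $\partial_tX\cdot\nu$ and the contribution of $\alpha^0$. Both are smooth on $I\times M$. Hence $\mu_t\in d_M^{1/2}C^\infty(M)$ for each $t$.

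We now make this uniform in $t$. By the closed graph theorem, there is $s$ such that
$$\|d_M^{-1/2}\mu\|_{C^2}\le C\|\mu\|_{H^{1/2(s)}}\qquad\text{for }\mu\in d_M^{1/2}C^\infty(M).$$
At a given time $t_0$, the Fredholm property yields
$$
\|\mu\|_{H^{1/2(s)}}\le C\big(\|r_M\mathsf A_{t_0}\mu\|_{H^{s-1}}+\|\mu\|_{L^2}\big). \tag{4.1}
$$
The map $\mathsf A\mapsto r_M\mathsf A$ sends the Fréchet space of even classical operators of order $1$ into $\mathcal L(H^{1/2(s)},H^{s-1}(M))$. It is linear with closed graph, so it is continuous. The family $\mathsf A_t$ is continuous in that Fréchet space. Hence (4.1), with $2C$ in place of $C$, holds for $\mathsf A_t$ when $t$ is near $t_0$.

Thus $m_t$ is locally bounded in $C^2(M)$. Weak continuity of $\mu_t$ and the Arzelà–Ascoli theorem give continuity in $C^1(M)$. ∎

### 4.2 Proof of Theorem 2.2 and Corollary 2.5

By Lemma 4.2 it suffices to show that $m_t=0$ on $\partial M$. We do so by computing the edge suction of classical aerofoil theory [24] from the weak formulation.

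*Coordinates.* Near a point of the edge choose a smooth family of coordinates $x=\Xi_t(\sigma,y_1,y_2)$ as follows:

- $\sigma$ parametrises $\partial M$;
- $-y_1$ is the distance to the edge within the sheet;
- $y_2$ is the signed distance to the smoothly extended sheet.

The sheet is then $\{y_2=0,\ y_1\le0\}$. On the edge, $\partial_{y_1}\Xi=n$ is the outer unit conormal and $\partial_{y_2}\Xi=\nu$. Lemma 4.2 gives $\mu_t=\sqrt{-y_1}\,k(t,\sigma,y_1)$, with $k$ continuous in $t$ with values in $C^1$. Put $\kappa(t,\sigma)=k(t,\sigma,0)$. It is a positive multiple of $m_t$ on $\partial M$.

*The velocity near the edge.* We have $|\omega|\le Cd_M^{-1/2}$. Integrating (2.1) first along the edge gives, for small $y$,
$$
|u(\Xi_t(\sigma,y))|\le Ch(y),\qquad h(y)=\int_0^\infty\frac{\tau^{-1/2}\,\mathrm d\tau}{|y+(\tau,0)|}. \tag{4.2}
$$
The function $h$ is homogeneous of degree $-1/2$ and has a logarithmic singularity on the negative $y_1$-axis. So $h\in L^2_{\rm loc}(\mathbb R^2)$.

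Now rescale the integration variables in (2.1) by $\varepsilon$ about the edge point with parameter $\sigma$. The majorant that gave (4.2) allows dominated convergence, and the limit is the field of a flat half-plane sheet. For $y$ off the negative axis and $\zeta=y_1+iy_2$,
$$
\sqrt\varepsilon\,u(\Xi_t(\sigma,\varepsilon y))\to\kappa\,(U_1n+U_2\nu),\qquad U_1-iU_2=\frac1{2\pi i}\int_0^\infty\frac{\mathrm d\tau}{2\sqrt\tau\,(\zeta+\tau)}=\frac{-i}{4\sqrt\zeta}. \tag{4.3}
$$

*The test fields.* Choose a divergence-free $Z\in C_c^\infty(\mathbb R^2;\mathbb R^2)$ with $Z(0)=(1,0)$, and a cut-off $\chi(t,\sigma)\ge0$. Define $\psi_\varepsilon$ by
$$
\psi_\varepsilon\circ\Xi_t=|\det\mathrm d\Xi_t|^{-1}\,\mathrm d\Xi_t\big(0,\ \chi\,Z(y/\varepsilon)\big).
$$
By Piola's identity, $\psi_\varepsilon$ is divergence-free. It is supported within $O(\varepsilon)$ of the edge, and its first derivatives in $(t,x)$ are $O(1/\varepsilon)$. By (4.2),
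$$\iint u\cdot\partial_t\psi_\varepsilon\,\mathrm dx\,\mathrm dt=O(\varepsilon^{1/2}).$$
By (4.2), (4.3) and dominated convergence,
$$
\iint u\otimes u:\nabla\psi_\varepsilon\,\mathrm dx\,\mathrm dt\longrightarrow\iint\chi\kappa^2\,\mathrm d\sigma\,\mathrm dt\ \int_{\mathbb R^2}U\otimes U:\nabla Z\,\mathrm dy .
$$

*The edge force.* Since $\operatorname{div}Z=0$, we may replace $U\otimes U$ by $U\otimes U-\frac12|U|^2\,\mathrm{Id}$. By (4.3), the rows of this matrix are
$$-\frac{y}{32|y|^2}\qquad\text{and}\qquad\frac{y^\perp}{32|y|^2}.$$
Their divergences are $-\frac\pi{16}\delta_0$ and $0$. So the integral over $\mathbb R^2$ equals $\pi/16$.

Condition (ii) of Definition 2.1 now gives $\iint\chi\kappa^2\,\mathrm d\sigma\,\mathrm dt=0$ for every $\chi$. By continuity, $\kappa=0$ for all $t\in I$, including any endpoint of $I$. Hence $m_t\in d_MC^\infty(M)$, which proves Theorem 2.2. ∎

For Corollary 2.5, suppose first that $\beta-3/2$ is a non-negative integer. Then Condition 2.3 holds, and Theorem 2.4 provides the sheet.

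Conversely, suppose that a smooth sheet exists. By Theorem 2.2 at $t=0$, near $\partial M$ we have $\mathrm d(d_M^\beta m)=\mathrm d(d_M^{3/2}\tilde m)$ with $\tilde m$ smooth. Both primitives vanish on $\partial M$, so $d_M^{\beta-3/2}m=\tilde m$. At a boundary point where $m\ne0$, this forces $\beta-3/2$ to be a non-negative integer. ∎
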